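\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathptmx,mathtools,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\de}{\partial}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\title{Building metrics with linear systoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

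\begin{abstract}
We show that every closed smooth manifold of dimension $n\geq 3$ carries metrics of bounded local geometry and arbitrarily large volume $V$ in which every homologically nontrivial cycle of dimension greater than $n/3$ has area at least a constant times $V$. The bound is optimal, and it holds for all coefficient groups at once. In particular the power law $\Z_2$-$(4,7)$-systolic freedom of Freedman and Hastings occurs, with no logarithmic loss, on every closed $11$-manifold whose fourth $\Z_2$-homology is nonzero.

The main tool is a filling, of linear volume, of the product of an arbitrary closed manifold $F$ with a long circle, across which no essential cycle of $F$ of positive dimension can be moved cheaply. We build it from a secret sharing scheme and an expanding action on the circle.
\end{abstract}

\maketitle

\section{Building metrics with linear systoles}

\subsection{Introduction}
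Systolic geometry began with inequalities, such as Loewner's theorem that a torus of small area has a short essential loop. For cycles of higher dimension it has become largely a subject of examples. Gromov \cite{Gro} found metrics on $S^3\times S^1$ in which the product of two complementary systoles far exceeds the volume. With integer coefficients this \emph{systolic freedom} turned out to be the general rule \cite{BK,KS}. Modulo $2$ the calibrations behind those results are unavailable, and the early examples \cite{Fre} had very little freedom. Freedman and Hastings \cite{FH} obtained nearly the largest possible amount by converting quantum codes into manifolds. In their construction the code dictates the topology. Here the manifold is given in advance, and only the metric is ours to choose. We first recall how freedom is measured.

\begin{definition}
Let $M$ be a closed Riemannian manifold and $\Lambda$ an abelian group. The \emph{area} of a Lipschitz singular $k$-chain with coefficients in $\Lambda$ is the total $k$-volume of the simplices that have nonzero coefficient. The \emph{systole} $\sys_k(M;\Lambda)$ is the infimal area of a cycle that is nonzero in $H_k(M;\Lambda)$.
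\end{definition}

For $\Lambda=\Z_2$ this is the usual systole. For $\Lambda=\Z$ we ignore multiplicities, which only makes lower bounds stronger.

\begin{definition}[\cite{FH}]
A family of Riemannian metrics is \emph{appropriately scaled} if its sectional curvatures are uniformly bounded in absolute value and its injectivity radii are uniformly bounded below. Such a family of $(p+q)$-manifolds, with volume tending to infinity, has \emph{power law $\Z_2$-$(p,q)$-systolic freedom} with exponent $\alpha>0$ if its $\Z_2$-systoles $\sys_p,\sys_q$ are finite and $\sys_p\cdot\sys_q=\Omega(\vol^{1+\alpha})$.
\end{definition}

The following known fact lets us count simplices instead of measuring area.

\begin{lemma}\label{deform}
Fix $r_0>0$. The members of an appropriately scaled family of closed $n$-manifolds have triangulations of bounded degree with $\Theta(\vol)$ simplices, each of diameter less than $r_0$ and uniformly biLipschitz to a standard simplex. Every $k$-cycle $z$, with any coefficients, is homologous to a simplicial cycle with $O(\area z)$ simplices.
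\end{lemma}

See \cite{BDG} for the triangulation, and \cite[Theorem 1.1.1]{FH} and its proof for the deformation of Federer and Fleming. That deformation projects $z$ to the $k$-skeleton with a bounded increase of area. Afterwards each $k$-simplex over which $z$ has nonzero degree is entirely covered, so the coefficients play no role in the estimate.

Thus every finite systole is $O(\vol)$, and $\alpha\leq1$. The main theorem of \cite{FH} gives a sequence of simply connected $11$-manifolds that attains $\alpha=1$ for $(p,q)=(4,7)$, up to polylogarithmic factors. Power law freedom on the single manifold $S^4\times S^7$ is obtained there only under conjectures about codes. Since then, quantum LDPC codes of linear distance have been found \cite{PK2,LZ}, and the passage from codes to manifolds has been developed further in \cite{Por,Gue,Zhu}. Fr\c{a}czyk and Lowe \cite{FL} proved linear lower bounds in small codimension for certain locally symmetric spaces, and deduced power law freedom for octonionic hyperbolic manifolds. In all of these families the topology varies. In the other direction, Alpert, Balitskiy and Guth \cite{ABG} showed that no power law is possible for $p=1$.

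Our main theorem is the following.

\begin{thm}\label{main}
Let $M$ be a closed smooth manifold of dimension $n\geq3$. There is an appropriately scaled family of metrics $g_L$ on $M$, $L\geq1$, such that
\[
\vol(M,g_L)=\Theta(L)\qquad\text{and}\qquad \sys_k(M,g_L;\Lambda)=\Theta(L)
\]
for every $k>n/3$ and every abelian group $\Lambda$ with $H_k(M;\Lambda)\neq0$. The constants depend only on $M$.

If $M$ is a union of three open sets, each contractible in $M$, then the metrics can be chosen so that this holds for every $k\geq2$.
\end{thm}

So if $p+q=n$, $p,q>n/3$ and $H_p(M;\Z_2)\neq0$, then $\sys_p\cdot\sys_q=\Theta(\vol^2)$. The exponent is exactly $\alpha=1$. This applies to $(4,7)$ in dimension $11$, to the middle dimension of every even-dimensional manifold with $n\geq4$, and to all $p,q\geq2$ when $n$ is $4$ or $5$. Nothing is assumed about orientability, the fundamental group or the tangent bundle. The case of $\CP^2$, singled out in \cite[\S4.4]{CK}, is included. By Lemma \ref{deform} the same statements hold for triangulations of bounded degree. We do not settle the degrees $2\leq k\leq n/3$ on a general manifold; see \S\ref{lowering}.

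Both parts of the theorem are special cases of one template.

\begin{thm}\label{template}
Let the closed smooth $n$-manifold $M$, $n\geq 3$, be the union of open sets $U_0,U_1,U_2$. There are $c>0$ and an appropriately scaled family $g_L$ with $\vol(M,g_L)=\Theta(L)$ such that the following holds. Every cycle of dimension $k\geq2$ and area less than $cL$, with any coefficients, is homologous to $z_0+z_1+z_2$, where $z_i$ is a cycle in $U_i$.
\end{thm}

No quantum code is used as an input, but the proof owes much to the codes used in \cite{FH}. Like the codes of \cite{HHO,PK1}, our model space is a circle bundle over a classical code. The estimate of \S\ref{rigidsec} adapts the argument by partial sums along the circle of Panteleev and Kalachev \cite{PK1}. Those papers twist the circle by rotations, which forces the base to grow with the circle. We twist by projective transformations, whose expansion was established by Bourgain and Yehudayoff \cite{BY} and, in the form we need, by Boutonnet, Ioana and Salehi Golsefidy \cite{BISG}. The base can then be one finite complex, independent of $L$. As a result we can use any homotopy that exists, with no estimate of its complexity. This is what allows $M$ to be arbitrary.

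\subsection{Secret sharing codes}\label{codes}
The classical code we use is Shamir's secret sharing scheme \cite{Sha}, in the cyclotomic form of Desmedt and Frankel \cite{DF}, which works over every abelian group. Property (2) below is the multiplicative property familiar from \cite{BGW}. A \emph{lattice} is a finitely generated free abelian group.

\begin{lemma}\label{sharing}
For all $\Delta,n\geq1$ there are lattices $R,S$, an element $\sigma\in R$ and homomorphisms $\iota_1,\dots,\iota_\Delta\colon S\to R$ such that:
\begin{enumerate}
\item If $I\subset\{1,\dots,\Delta\}$ and $|I|<\Delta/n$, then the map $\Z\oplus S^I\to R$ given by $\sigma$ and the $\iota_e$, $e\in I$, is split injective.
\item For $1\leq j\leq n$ we have $\sigma^{\otimes j}=\sum_e\iota_e^{\otimes j}(s_{j,e})$ for some $s_{j,e}\in S^{\otimes j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta$ be a root of unity of prime order greater than $\Delta$, and let $\cO=\Z[\zeta]$. The elements $\alpha_e=(\zeta^e-1)/(\zeta-1)$, $0\leq e\leq\Delta$, differ pairwise by units, and $\alpha_0=0$. So Lagrange interpolation at these points is valid over $\cO$. Let $\mathcal P$ be the lattice of polynomials $P\in\cO[x]$ with $\deg P<\Delta/n$ and $P(0)\in\Z$. Put $R=\Hom(\mathcal P,\Z)$, $S=\Hom(\cO,\Z)$ and $\sigma(P)=P(0)$. Let $\iota_e$ be dual to evaluation at $\alpha_e$.

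For $|I|<\Delta/n$ the evaluation map $\mathcal P\to\Z\oplus\cO^I$ is onto, and (1) follows by duality. A product of $j\leq n$ elements of $\mathcal P$ has degree less than $\Delta$. Hence there are $c_e\in\cO$ with
\[
P_1(0)\cdots P_j(0)=\sum_{e=1}^{\Delta}c_e\,P_1(\alpha_e)\cdots P_j(\alpha_e).
\]
Apply an additive retraction $\cO\to\Z$. The $e$-th term becomes a $\Z$-multilinear form in the values $P_i(\alpha_e)$, which gives (2).
\end{proof}

Let $\bar R=R/\Z\sigma$, a lattice, and let $\bar\iota_e\colon S\to\bar R$ be induced by $\iota_e$. We now join copies of the scheme into a directed graph $\cG_\infty$ with a lattice at each vertex and each edge. The vertices are the finite words $w$ in the letters $1,2$, and
\[
N_\emptyset=\Z,\qquad N_{w1}=N_w\otimes R,\qquad N_{w2}=N_w\otimes\bar R .
\]
Each edge $\ep$ has a lattice $N_\ep$ and maps $\de_0,\de_1$ to the lattices at its tail and head. For each word $w$ there are $\Delta+1$ edges:
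\begin{itemize}
\item an edge $(w,0)$ from $w$ to $w1$, with lattice $N_w$, $\de_0x=x$ and $\de_1x=x\otimes\sigma$;
\item for $1\leq e\leq\Delta$, an edge $(w,e)$ from $w1$ to $w2$, with lattice $N_w\otimes S$, $\de_0=1\otimes\iota_e$ and $\de_1=1\otimes\bar\iota_e$.
\end{itemize}
Let $\cG_r$ be the finite subgraph spanned by the words of length at most $r$.

Identify $\T=\R/\Z$ with the projective line by $t\mapsto\tan\pi t$, so that $G=\PSL_2(\R)$ acts on $\T$. Given $\gamma_1,\dots,\gamma_\Delta\in G$, put $\gamma_{(w,e)}=\gamma_e$ and $\gamma_{(w,0)}=1$. An \emph{arc set} is a finite union $A\subset\T$ of closed arcs, and $|A|$ is its measure. A \emph{divisor} with coefficients in an abelian group $\Pi$ is a finitely supported function $u\colon\T\to\Pi$. We write $u(J)=\sum_{t\in J}u(t)$.

The next lemma plays the part of the distance bound for a code. It is proved in \S\ref{rigidsec}.

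\begin{lemma}[Rigidity]\label{rigid}
For each $n$ there are $\Delta$ and $\gamma_1,\dots,\gamma_\Delta\in G$ such that for each $r\geq1$ there are $C,\eta>0$ with the following property. Let $\Pi$ be an abelian group and $A$ an arc set with $|A|\leq\eta$. Let $y$ be a divisor with coefficients in $\Pi$, supported in $A$. Suppose there are divisors $u_\ep$ with coefficients in $\Pi\otimes N_\ep$, one for each edge of $\cG_r$, such that
\begin{equation}\label{checks}
\sum_{\ep\text{ leaves }w}\de_0u_\ep(J)-\sum_{\ep\text{ enters }w}\de_1u_\ep(\gamma_\ep^{-1}J)=
\begin{cases}y(J)&w=\emptyset,\\0&w\neq\emptyset\end{cases}
\end{equation}
for every vertex $w$ of $\cG_r$ and every arc $J$ with both endpoints outside $A$. Then there is an arc set $A'\supset A$, with $|A'|\leq C|A|<1$, such that $y$ sums to zero on each component of $A'$.
\end{lemma}

For the rest of this section, $\Delta$ and the $\gamma_e$ are those of the lemma.

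\subsection{Bounded local geometry}\label{bounded}
Our metrics are obtained by stretching a singular foliation of codimension one in the transverse direction.

A \emph{Haefliger structure} \cite{Hae} will always be co-oriented, $C^\infty$ and of codimension one. It is given by an open cover $\{V_a\}$ of a space, continuous functions $f_a\colon V_a\to\R$, and a cocycle of germs of increasing $C^\infty$ diffeomorphisms of $\R$ relating the functions on overlaps. We call $(V_a,f_a)$ a \emph{chart}, and we admit every chart compatible with these. Haefliger structures pull back under continuous maps. A \emph{Morse structure} on a manifold is a Haefliger structure whose functions are smooth with nondegenerate critical points. We use two classical facts.

\begin{itemize}
\item[(H1)] Every Haefliger structure on a finite $2$-complex extends over the cone on that complex. This is the $2$-connectivity of the classifying space $B\overline\Gamma_1$, due to Haefliger, Mather and Thurston \cite{Hae,Mat,Thu}.
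\item[(H2)] A Haefliger structure on a compact manifold is described by a smooth bundle with one-dimensional fibers, foliated transversely to the fibers near a continuous section. The functions $f_a$ are the transverse coordinates of the section \cite{Hae}. By approximation and transversality, an arbitrarily small motion of the section gives a Morse structure. The section can be kept fixed on a closed set near which the $f_a$ are already smooth submersions.
\end{itemize}

\begin{lemma}[Stretching]\label{stretch}
Let a closed manifold $M$ have a Morse structure, and fix a finite cover by charts $(V_a,f_a)$. There are $r_0,C>0$ and an appropriately scaled family $g_L$, $L\geq1$, with $\vol(M,g_L)=\Theta(L)$, such that each $g_L$-ball of radius $r_0$ lies in some $V_a$ and is mapped by $f_a$ into an interval of length $C/L$.
\end{lemma}

The proof is in Appendix \ref{stretchapp}.

\subsection{Naive attempt}
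This subsection is motivation only. Suppose first that two open sets cover $M$, and stretch a function that separates their complements. A cycle of area much less than $L$ can be pushed off some level set, and then it falls apart into two cycles. This handles the degrees $k>n/2$. It never handles two complementary degrees.

With three sets, a partition of unity maps $M$ to a triangle. The preimage of a small disk $D$ in the interior is a product $F\times D$, and outside it we can stretch the angle around $D$. We are left with the problem of filling in $F\times\de D$, where $\de D$ now has length $L$. If we use a round disk, the volume is of order $L^2$. If we use a disk of area $O(L)$, there are short paths across it between distant points of the circle. Cycles of $F$ can travel along those paths, and the lower bound is lost.

We will accept the short paths and give up the product metric. In our filling, an essential cycle of $F$ that leaves the boundary is split into $\Delta$ shares, and the shares are carried to different places by the maps $\gamma_e$. They must be brought together again before they can cancel. Expansion makes this expensive.

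\subsection{Building a filling of $F\times\T$}\label{building}
Let $F$ be a nonempty closed manifold of dimension at most $n$, not necessarily connected. Triangulate $F$, order the vertices, and identify all vertices to a single base point. Call the resulting simplicial set $\bar F$. The map $H_j(F;\Lambda)\to H_j(\bar F;\Lambda)$ is injective for $j\geq1$.

Let $\tilde\Z[\bar F]$ be the free simplicial abelian group on $\bar F$ modulo the base point. For a lattice $N$, let $K(N)$ be the geometric realization of $\tilde\Z[\bar F]\otimes N$. This is the Dold--Thom construction. The space $K(N)$ is a topological abelian group and a countable CW complex with one vertex, and $\pi_1K(N)=H_1(\bar F)\otimes N$. It depends functorially and additively on $N$, and $\bar F\subset K(\Z)$.

A formal sum of simplices of $K(N)$ can be added up in $\tilde\Z[\bar F]\otimes N$. This operation is a chain map. It induces homomorphisms
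\begin{equation}\label{kappa}
\kappa\colon\tilde H_j(K(N);\Lambda)\longrightarrow\tilde H_j(\bar F;\Lambda)\otimes N ,
\end{equation}
natural in $N$. For $N=\Z$, $\kappa$ is a left inverse of the map induced by $\bar F\subset K(\Z)$.

For $r\leq\infty$ let $Y_r$ be the graph of spaces over $\cG_r$ with vertex spaces $K(N_w)$ and cylinders $K(N_\ep)\times[0,1]$, attached by $\de_0$ and $\de_1$. The zero elements form a copy of $\cG_r$ in $Y_r$. The next lemma is where the multiplicative property is used. Its proof combines the polynomial functors of Eilenberg and Mac\,Lane \cite{EM} with an iteration in the spirit of the mitoses of \cite{BDH}.

\begin{lemma}\label{null}
For some finite $r\geq1$ the map $\bar F\subset K(N_\emptyset)\to Y_r/\cG_r$ is null-homotopic.
\end{lemma}

\begin{proof}
A homotopy has compact image, so it suffices to treat $W=Y_\infty/\cG_\infty$. Let $X=\bigvee_wK(N_w)\subset W$ and $X'=\bigvee_\ep K(N_\ep)$. Then $W/X=\Sigma X'$, and we have the exact sequence of integral homology
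\begin{equation}\label{les}
\tilde H_i(X')\xrightarrow{\ \de\ }\tilde H_i(X)\to\tilde H_i(W)\to\tilde H_{i-1}(X')\xrightarrow{\ \de\ }\tilde H_{i-1}(X),\qquad \de=\de_1-\de_0 .
\end{equation}

{\bf $W$ is simply connected.} By van Kampen's theorem $\pi_1W$ is generated by the groups $H_1(\bar F)\otimes N_w$, and the two images of each edge group are identified. Let $x\in H_1(\bar F)\otimes N_w$. By Lemma \ref{sharing}(2) with $j=1$, we have in $\pi_1W$
\[
x=x\otimes\sigma=\prod_e\bigl(x\otimes\iota_e s_{1,e}\bigr)=\prod_e\bigl(x\otimes\bar\iota_e s_{1,e}\bigr)=1 ,
\]
because $\sigma$ is zero in $\bar R$.

{\bf An identity in group rings.} Fix a vertex $v$. For a lattice $N$, let $I(N)$ be the augmentation ideal of the group ring $\Z[\Hom(N_v,N)]$. Let $Q$ be the cokernel of
\[
\de=\de_1-\de_0\colon\bigoplus_\ep I(N_\ep)\longrightarrow\bigoplus_wI(N_w),
\]
and let $Q^j$ be the image in $Q$ of $\bigoplus_wI(N_w)^j$. We claim that $Q^j=Q^{j+1}$ for $1\leq j\leq n$.

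The rule $f_1\otimes\dots\otimes f_j\mapsto\prod_i([f_i]-[0])$ defines a surjection $\Hom(N_v,N)^{\otimes j}\to I(N)^j/I(N)^{j+1}$, natural in $N$. So $Q^j/Q^{j+1}$ is generated by the images of tensors $\tau\in\Hom(N_v,N_w)^{\otimes j}$. Move $\tau$ along the edge $(w,0)$ and then along the edges $(w,e)$. In $Q^j/Q^{j+1}$ this gives
\[
\tau=\tau\otimes\sigma^{\otimes j}=\sum_e\tau\otimes\iota_e^{\otimes j}(s_{j,e})=\sum_e\tau\otimes\bar\iota_e^{\otimes j}(s_{j,e})=0 .
\]
This proves the claim. Hence $Q=Q^{n+1}$, and the element $[\mathrm{id}]-[0]$ of $I(N_v)$ can be written as
\begin{equation}\label{identity}
[\mathrm{id}]-[0]=\de\omega_v+\rho_v,\qquad \omega_v\in\bigoplus_\ep I(N_\ep),\quad\rho_v\in\bigoplus_wI(N_w)^{n+1}.
\end{equation}

{\bf A section of $\de$.} Let $\sum m_i[f_i]\in\Z[\Hom(N_v,N)]$ act from $\tilde H_*(K(N_v))$ to $\tilde H_*(K(N))$ by $\sum m_iK(f_i)_*$. Then $I(N)^{n+1}$ acts as zero in degrees at most $n$. Indeed, it is spanned by the products $\prod_{i=0}^n([f_i]-[0])$. Such a product acts by the diagonal $K(N_v)\to K(N_v)^{n+1}$, followed by $\prod_i(1-p_{i*})$, followed by $(x_i)\mapsto\sum_i K(f_i)x_i$. Here $p_i$ sets the $i$-th coordinate to zero. A product cell of dimension at most $n$ has the vertex as one of its factors, so it is fixed by some $p_i$. Since the $p_i$ commute, the middle operator vanishes on cellular chains in these degrees.

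The element $\omega_v$ is a finite integer combination of homomorphisms $f\colon N_v\to N_\ep$. Form the same combination of the maps $\Sigma K(f)$, in any order, using the suspension coordinate. Doing this for every $v$ gives a map $s\colon\Sigma X\to\Sigma X'$. By \eqref{identity}, $\de s_*$ is the identity of $\tilde H_i(X)$ for $i\leq n$.

{\bf Conclusion.} Let $C_s$ be the mapping cone of $s$, and consider $W\to\Sigma X'\to C_s$. For $i\leq n+1$ the group $\tilde H_i(\Sigma X')$ is the direct sum of $\ker\de$ and the image of the injective map $s_*$. So $\ker\de$ maps isomorphically to $\tilde H_i(C_s)$. By \eqref{les}, $\tilde H_i(W)$ maps onto $\ker\de$, and does so injectively for $i\leq n$. Both $W$ and $C_s$ are simply connected. By Whitehead's theorem $W\to C_s$ is $(n+1)$-connected, so it is injective on homotopy classes of maps from $\bar F$. The composite $\bar F\subset X\to W\to C_s$ is constant.
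\end{proof}

Fix such an $r$. Let $E\to Y_r$ be the flat circle bundle made from the pieces $K(N_w)\times\T$ and $K(N_\ep)\times[0,1]\times\T$ by the identifications
\[
(x,0,t)\sim(\de_0x,t),\qquad(x,1,t)\sim(\de_1x,\gamma_\ep t).
\]
Let $B\subset E$ be the part over $\cG_r\subset Y_r$. It is a finite $2$-complex, and setting $x=0$ retracts $E$ onto it. Over the open star of a vertex $w$ there is a circle coordinate $t_w$. It equals $t$ on the vertex piece and on the edges leaving $w$, and it equals $\gamma_\ep t$ on an edge $\ep$ entering $w$. Local real lifts of the $t_w$ define a Haefliger structure on $E$, which is pulled back from $B$ by the retraction.

By (H1) the structure extends over $E\cup CB$, where $CB$ is the cone on $B$. We take it to be constant in the cone direction near $B$.

Since $G$ is connected, the pair $(E,B)$ is homeomorphic to $(Y_r\times\T,\cG_r\times\T)$ by a map that is the identity on the vertex pieces. Lemma \ref{null} therefore shows that the natural map
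\[
\psi_0\colon F\times\T\longrightarrow K(N_\emptyset)\times\T\subset E
\]
is null-homotopic in $E/B\simeq E\cup CB$. Let $D$ be the unit disk, with $\de D=\T$. Extend $\psi_0$ to $\varphi\colon F\times D\to E\cup CB$, independent of the radius where the radius is at least $1/3$. Pull the Haefliger structure back by $\varphi$. Then use (H2) to make it a Morse structure, with no change where the radius is at least $1/2$. There it is given by the angle.

Near the compact set $\varphi^{-1}(E)$, the foliated bundle of (H2) is pulled back from the flat circle bundle $E\to Y_r$. So a small motion of the section slides $\varphi|_{\varphi^{-1}(E)}$ along the circle fibers, and this preserves the preimage of $B$. We obtain a continuous map
\[
\psi\colon F\times D\longrightarrow E/B,
\]
equal to the moved map on $\varphi^{-1}(E)$ and to the base point on $\varphi^{-1}(CB)$. It is given by $\psi_0$ where the radius is at least $1/2$.

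Call a chart $(V,f)$ of the Morse structure \emph{adapted} if there is a vertex $w$ with the following property. For each $x\in V$, either $\psi(x)$ is the base point, or it lies over the open star of $w$ and $t_w(\psi(x))=f(x)\bmod1$. By construction, every point of $F\times\operatorname{int}D$ lies in an adapted chart.

\subsection{Thin chains in the filling}
Let $A_0$ be an arc set. Call a singular chain in $F\times\operatorname{int}D$ \emph{$A_0$-thin} if each of its simplices lies in an adapted chart $(V,f)$ and is mapped into $A_0$ by $f\bmod 1$. We use polar coordinates on the collar $F\times\T\times(\frac12,1)$.

\begin{prop}\label{filling}
There are $C_1,\eta_1>0$ with the following property. Let $A_0$ be an arc set with $|A_0|\leq\eta_1$. Let $z$ be an $A_0$-thin $k$-chain, with $k\geq2$ and any coefficients $\Lambda$, whose boundary lies in $F\times A_0\times(\frac12,1)$. Then $\de z$ bounds in $F\times A'\times(\frac12,1)$ for some arc set $A'\supset A_0$ with $|A'|\leq C_1|A_0|$.
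\end{prop}

\begin{proof}
Put $A_1=\bigcup_\ep\gamma_\ep^{-1}A_0$ and $A=\bigcup_\ep\gamma_\ep A_1$. Then $A_0\subset A_1\subset A$ and $|A|=O(|A_0|)$. Take $\eta_1$ so small that $|A|<1$ and $|A|\leq\eta$, with $\eta$ as in Lemma \ref{rigid}. Let $E_A\subset E/B$ be the image of the sets $K(N_w)\times A$ and $K(N_\ep)\times[0,1]\times A_1$. Since $z$ is thin, $\psi$ maps it into $E_A$.

Let $j=k-1\geq1$ and $\Pi=H_j(\bar F;\Lambda)$. The class of $\de z$ consists of one element of $H_j(F;\Lambda)\subset\Pi$ for each component of $A_0$. Place each element at a point of its component. This gives a divisor $y$.

The vertex pieces of $E_A$ form the wedge $\bigvee_wK(N_w)\wedge A_+$. The quotient of $E_A$ by this wedge is the suspension of $\bigvee_\ep K(N_\ep)\wedge(A_1)_+$. So, with coefficients $\Lambda$ in $\tilde H_j$, there is an exact sequence
\[
\bigoplus_\ep\tilde H_j(K(N_\ep))\otimes H_0(A_1;\Z)\longrightarrow\bigoplus_w\tilde H_j(K(N_w))\otimes H_0(A;\Z)\longrightarrow\tilde H_j(E_A),
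\]
whose first map is $\de_0\otimes1-\de_1\otimes\gamma_{\ep*}$. The cycle $\psi_*\de z$ lies in the piece $w=\emptyset$ and bounds in $E_A$. Choose a preimage of its class under the first map, and apply the natural map $\kappa$ of \eqref{kappa}. Represent the result by divisors $u_\ep$ supported in $A_1$, with coefficients in $\Pi\otimes N_\ep$.

These divisors satisfy \eqref{checks} whenever $J$ is a component of $A$. All the divisors $y$, $u_\ep$ and $\gamma_{\ep*}u_\ep$ are supported in $A$, so \eqref{checks} holds for every arc with endpoints outside $A$. Lemma \ref{rigid} gives an arc set $A'$ of measure $O(|A_0|)$ on each component of which $y$ sums to zero. Since $H_j(F;\Lambda)$ injects into $\Pi$, the class of $\de z$ vanishes in $F\times A'\times(\frac12,1)$.
\end{proof}

\subsection{Proofs of Theorems \ref{template} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{template}]
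A smooth partition of unity $\rho=(\rho_0,\rho_1,\rho_2)$ subordinate to the cover maps $M$ to a triangle. Choose a regular value in the interior, and a small round disk around it, which we identify with $D$. Its preimage is a product $F\times D\subset U_0$, where $F$ is a closed $(n-2)$-manifold. If $F$ is empty, the steps below that concern it are simply omitted. Put
\[
M_{\rm in}=F\times\operatorname{int}D,\qquad M_{\rm out}=M\setminus(F\times\tfrac12D),
\]
and let $\theta\colon M_{\rm out}\to\T$ be the direction of $\rho$ as seen from the center of $D$.

If $\theta(x)$ does not point to the closed side $\rho_i=0$, then $x\in U_i$. No direction points to all three sides. So there is $\ell>0$ such that
\begin{equation}\label{lebesgue}
\text{for each arc $J$ with $|J|<\ell$, the set $\theta^{-1}(J)$ lies in some $U_i$.}
\end{equation}
Perturb $\theta$ slightly, away from $F\times D$, so that its critical points are nondegenerate. Then \eqref{lebesgue} persists with a smaller $\ell$.

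The local lifts of $\theta$ and the structure of \S\ref{building} agree on the collar. Together they form a Morse structure on $M$. Cover $M$ by finitely many charts, each of which is either an adapted chart in $M_{\rm in}$ or a chart in $M_{\rm out}$ whose function lifts $\theta$. Let $g_L$ and $r_0$ come from Lemma \ref{stretch}, and triangulate as in Lemma \ref{deform}.

Let $k\geq2$. A $k$-cycle of area less than $cL$ is homologous to a simplicial cycle $z$ with $O(cL)$ simplices. Assign to each of these simplices a chart that contains it and maps it into an interval of length $O(1/L)$. The union of these intervals modulo $1$ is an arc set $A_0$ with $|A_0|=O(c)$. Choose $c$ so small that $|A_0|\leq\eta_1$ and $C_1|A_0|<\ell$. This choice is independent of $L$ and of the coefficients.

Write $z=z_{\rm in}+z_{\rm out}$ according to the type of the assigned chart. Then $z_{\rm in}$ is $A_0$-thin and $z_{\rm out}$ lies in $\theta^{-1}(A_0)$. So $\de z_{\rm in}=-\de z_{\rm out}$ lies in
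\[
M_{\rm in}\cap\theta^{-1}(A_0)=F\times A_0\times(\tfrac12,1).
\]
By Proposition \ref{filling}, $\de z_{\rm in}=\de b$ for a chain $b$ in $F\times A'\times(\frac12,1)$, where $A'\supset A_0$ and $|A'|<\ell$. Thus
\[
z=(z_{\rm in}-b)+(z_{\rm out}+b).
\]
The first term is a cycle in $F\times D\subset U_0$. The second is a cycle in $\theta^{-1}(A')$. It splits into one cycle for each component of $A'$, and by \eqref{lebesgue} each of these lies in some $U_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bounds follow from Lemma \ref{deform}. Let $k_0=\lfloor n/3\rfloor+1\geq2$, and triangulate $M$. For $i=0,1,2$, take the barycenters of the simplices whose dimension lies in $[ik_0,(i+1)k_0)$. Let $U_i$ be the union of their open stars in the barycentric subdivision. The three sets cover $M$, because $3k_0>n$. Each $U_i$ deformation retracts to the full subcomplex on its barycenters, which has dimension less than $k_0$. So $H_k(U_i;\Lambda)=0$ for $k\geq k_0$. By Theorem \ref{template}, every $k$-cycle of area less than $cL$ is then null-homologous.

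For the last assertion, apply Theorem \ref{template} to the given cover.
\end{proof}

\subsection{Lowering the degree}\label{lowering}
The statement one would like has no restriction involving $n/3$.

\begin{conjecture}
Theorem \ref{main} holds for all $k\geq2$ on every closed manifold.
\end{conjecture}

We have not proved this, and Theorem \ref{template} cannot give it. A cohomology class that vanishes on each of three covering sets has zero cube. So the template says nothing about the $2$-systole of $\CP^3$, where $k=n/3$.

Metrics with linear $\Z_2$-systole in this case would need a stronger kind of expansion. The generator $a\in H^2(\CP^3;\Z_2)$ would vanish on every subcomplex with $o(L)$ simplices. Since $a^3\neq0$, no map to a $2$-complex could have all its fibers inside such subcomplexes. Our model $E$ lies over the $2$-complex $B$. We expect that the conjecture requires replacing $\cG_r$ by a high-dimensional expander that still carries a multiplicative code and still twists a circle. We do not know how to build one.

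\section{Rigidity}\label{rigidsec}
In this section we prove Lemma \ref{rigid}. The proof is the usual argument for expander codes \cite{SS}, applied to the arcs of one length scale at a time.

\subsection{Arcs and the group $G$}
Regard a divisor $u$ as a periodic function on $\R$, and put
\[
\phi_u(s)=\bigl|\{t\in\T: u((t,t+s])\neq0\}\bigr|,\qquad\Phi_u(h)=\sup_{0\leq s\leq h}\phi_u(s).
\]
Sums over adjacent intervals add. Therefore
\begin{equation}\label{subadd}
\phi_u(s+s')\leq\phi_u(s)+\phi_u(s'),\qquad\phi_u(s)\leq\phi_u(s+s')+\phi_u(s').
\end{equation}
In particular $\Phi_u(ih)\leq i\,\Phi_u(h)$ for positive integers $i$. Also $\Phi_u(h)\to0$ as $h\to0$, because $u$ has finite support.

We use $G$ to parametrize arcs. Let $m$ be Haar measure. For $0<h<1$ put
\[
J_h(g)=g\bigl((0,h]\bigr),\qquad X_h(u)=\{g\in G: u(J_h(g))\neq0\}.
\]
Each $g\in G$ is uniquely a map $x\mapsto ax/(1+bx)$, with $a>0$ and $x=\tan\pi t$, followed by a rotation. Let $\Omega$ be the set where $\frac12<a<4$ and $|b|<1$. Fix a bounded symmetric open neighborhood $\cU$ of the identity. Fix also a bounded open set $\Omega'\supset\cU\Omega$ that is invariant under left multiplication by rotations.

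\begin{lemma}\label{compare}
There are $C_0\geq1$ and $0<h_0<1$ such that for every divisor $u$ and every $0<h\leq h_0$,
\[
C_0^{-1}\Phi_u(h)\leq m(X_h(u)\cap\Omega)\leq m(X_h(u)\cap\Omega')\leq C_0\Phi_u(h).
\]
\end{lemma}

\begin{proof}
Averaging over rotations gives $m(X_h(u)\cap\Omega)=\int_\Omega\phi_u(|J_h(g)|)\,dm(g)$, and likewise for $\Omega'$. On $\Omega'$ we have $|J_h(g)|=O(h)$, so the upper bound follows from \eqref{subadd}.

For the lower bound, let $s\leq h$ and average the second inequality of \eqref{subadd} over $s'\in[h,2h]$. This gives $\Phi_u(h)\leq\frac2h\int_h^{3h}\phi_u$. For small $h$ and $g\in\Omega$,
\[
|J_h(g)|=\frac1\pi\arctan\frac{a\tan\pi h}{1+b\tan\pi h},
\]
and $|J_h(g)|/h\to a$ in $C^1$ as $h\to0$, uniformly on $\Omega$. So for small $h$ and fixed $b$, the map $a\mapsto|J_h(g)|$ has derivative in $(0,2h]$ and its image contains $[h,3h]$. Hence
\[
\int_{1/2}^4\phi_u(|J_h(g)|)\,da\geq\frac1{2h}\int_h^{3h}\phi_u\geq\frac14\Phi_u(h).
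\]
The density of $m$ in these coordinates is bounded below on $\Omega$, and the lemma follows.
\end{proof}

\subsection{Expansion of small sets}
We use the restricted spectral gap theorem, applied to the dense subgroup $\PSL_2(\mathbb Q)$ of $G$.

\begin{thm}[{\cite[Theorem B]{BISG}}]\label{gap}
Let $Z\subset G$ be a bounded open set and $\cU_1$ a neighborhood of the identity. There are a finite set $T\subset\cU_1$ and a finite-dimensional subspace $\mathcal V\subset L^2(Z)$ such that the measure $\mu=\frac1{2|T|}\sum_{g\in T}(\delta_g+\delta_{g^{-1}})$ satisfies $\|\mu*f\|_2\leq\frac12\|f\|_2$ for all $f\in L^2(Z)$ orthogonal to $\mathcal V$.
\end{thm}

\begin{lemma}\label{expand}
For each $n$ there are $\gamma_1,\dots,\gamma_\Delta\in\cU$ and $\delta>0$ such that every measurable $X\subset\Omega'$ with $m(X)\leq\delta$ satisfies
\[
m\{g:\gamma_eg\in X\text{ for at least }\Delta/n\text{ indices }e\}\leq\frac{m(X)}{4C_0^2}.
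\]
The same holds with $\gamma_e^{-1}$ in place of $\gamma_e$.
\end{lemma}

\begin{proof}
Choose $i$ with $(3/4)^i\leq1/(2nC_0)$, and a symmetric $\cU_1$ with $\cU_1^i\subset\cU$. Apply Theorem \ref{gap} with $Z=\cU\Omega'$. If $f\in L^2(Z)$ is supported on a set of small enough measure, then its projection to $\mathcal V$ has norm at most $\frac14\|f\|_2$. This follows from the Cauchy--Schwarz inequality applied to an orthonormal basis of $\mathcal V$. For such $f$ we get $\|\mu*f\|_2\leq\frac34\|f\|_2$.

Let $\gamma_1,\dots,\gamma_\Delta$ be the $(2|T|)^i$ products that occur in $\mu^{*i}$, listed with repetition. The list is invariant under inversion. For $i'\leq i$ the function $\mu^{*i'}*1_X$ is supported on a subset of $Z$ of measure at most $\Delta\,m(X)$. So for small $\delta$ we can iterate, and
\[
\|\mu^{*i}*1_X\|_2^2\leq\frac{m(X)}{4n^2C_0^2}.
\]
On the set in question $\mu^{*i}*1_X\geq1/n$. Now apply Chebyshev's inequality.
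\end{proof}

\subsection{Proof of Lemma \ref{rigid}}
Take the $\gamma_e$ from Lemma \ref{expand}. The implied constants below depend only on $n$, $r$ and these elements. Write $u_w$ for the divisor on the edge $(w,0)$, and put $u_w=0$ when $w$ has length $r$. For a shorter word $w$, the conditions \eqref{checks} at the vertices $w1$ and $w2$ read
\begin{align}
u_w(J)\otimes\sigma-\sum_{e=1}^\Delta\iota_e\,u_{(w,e)}(J)&=u_{w1}(J),\label{one}\\
\sum_{e=1}^\Delta\bar\iota_e\,u_{(w,e)}(\gamma_e^{-1}J)&=u_{w2}(J).\label{two}
\end{align}
We show that, if $|A|$ is small enough,
\begin{equation}\label{goal}
\Phi_{u_w}(h_0)=O(|A|)
\end{equation}
for all $w$. The proof is by downward induction on the length of $w$, and the case of length $r$ is trivial. Assume \eqref{goal} for $w1$ and $w2$.

{\bf One scale.} Collect the shares into two divisors with coefficients in $(\Pi\otimes N_w\otimes S)^\Delta$:
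\[
v=(u_{(w,e)})_{e=1}^\Delta,\qquad v'=(\gamma_{e*}u_{(w,e)})_{e=1}^\Delta .
\]
Put $\Psi(h)=\max(\Phi_v(h),\Phi_{v'}(h))$. Fix $h\leq h_0$. Call $g$ \emph{bad} if an endpoint of $J_h(g)$ lies in $A$, or if $g\in X_h(u_{w1})\cup X_h(u_{w2})$. The bad part of $\Omega$ has measure $O(|A|)$, uniformly in $h$. For the endpoints this follows from rotation invariance. For the rest it follows from Lemma \ref{compare} and the induction hypothesis.

Suppose $g\in X_h(v)\cap\Omega$ is not bad, and let $J=J_h(g)$. Then \eqref{one} holds with right side zero, and some $u_{(w,e)}(J)$ is nonzero. A split injection stays injective after any tensor product. So by Lemma \ref{sharing}(1), at least $\Delta/n$ of the $u_{(w,e)}(J)$ are nonzero. For each such $e$ we have $\gamma_eg\in X_h(v')\cap\Omega'$.

Lemma \ref{sharing}(1) also shows that $S^I\to\bar R$ is split injective for $|I|<\Delta/n$. So the same reasoning applies to \eqref{two}. If $g\in X_h(v')\cap\Omega$ is not bad, then $\gamma_e^{-1}g\in X_h(v)\cap\Omega'$ for at least $\Delta/n$ indices $e$.

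Now suppose $\Psi(h)\leq\delta/C_0$. By Lemma \ref{compare}, the sets $X_h(v)\cap\Omega'$ and $X_h(v')\cap\Omega'$ have measure at most $C_0\Psi(h)\leq\delta$. Lemma \ref{expand} applies to both, and with the lower bound of Lemma \ref{compare} it gives
\[
C_0^{-1}\Psi(h)\leq\frac{C_0\Psi(h)}{4C_0^2}+O(|A|).
\]
Thus there is a constant $C_2$, independent of $h$, such that
\begin{equation}\label{boot}
\Psi(h)\leq\delta/C_0\quad\Longrightarrow\quad\Psi(h)\leq C_2|A| .
\end{equation}

{\bf All scales.} Assume $2C_2|A|\leq\delta/C_0$. The hypothesis of \eqref{boot} holds at $h=2^{-i}h_0$ for large $i$, since $\Psi(h)\to0$. If it holds at $h\leq h_0/2$, then $\Psi(2h)\leq2\Psi(h)\leq2C_2|A|$, so it holds at $2h$. Hence $\Psi(h_0)\leq C_2|A|$.

By \eqref{one}, $u_w(J)=0$ whenever $v(J)=0$, $u_{w1}(J)=0$ and the endpoints of $J$ are outside $A$. Therefore
\[
\Phi_{u_w}(h_0)\leq\Psi(h_0)+\Phi_{u_{w1}}(h_0)+2|A|=O(|A|).
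\]
This proves \eqref{goal}. There are finitely many words, so a single bound $|A|\leq\eta$ serves for all of them.

{\bf The set $A'$.} At the root, \eqref{checks} says that $y(J)=u_\emptyset(J)$. So $\Phi_y(h_0)=O(|A|)$, and then $\Phi_y(1)=O(|A|)$ by \eqref{subadd}. For small $\eta$ this gives $\phi_y(1)<1$, which means $y(\T)=0$. By Fubini's theorem there is $t_0$ such that the step function $t\mapsto y((t_0,t])$ on $\T$ is nonzero only on a set of measure $O(|A|)$. Let $A'$ be the union of $A$ with the closure of that set. It is an arc set of measure $O(|A|)$, and this is less than $1$ if $\eta$ is small. The step function vanishes immediately before and after each component of $A'$. So $y$ sums to zero on each component. \qed

\appendix
\section{Stretching a Morse structure}\label{stretchapp}
Here we prove Lemma \ref{stretch}. Shrink the cover to open sets $V_a'$ with closure in $V_a$. Let $\omega=\sum_a\chi_a\,df_a$, where $\{\chi_a\}$ is a partition of unity. On each $V_a$ the form $\omega$ is a smooth positive multiple of $df_a$. Fix a metric $g$ on $M$.

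{\bf Regular points.} Away from the critical points we use $g+L^2\omega^2$. Take local coordinates $(\xi,t)$ in which $t$ is the function of a chart. In the stretched coordinates $(\xi,Lt)$, this metric is uniformly positive definite, and its coefficients and all their derivatives are bounded independently of $L\geq1$. Call a family of metrics with this property \emph{uniform} in these coordinates. A convex combination of uniform families, with smooth weights independent of $L$, is uniform.

{\bf Critical points.} On $\R^i\times\R^{n-i}$ put
\[
Q=|x|^2-|y|^2,\qquad P=|x||y|,\qquad H=\{P\leq1\},\qquad H_s=H\cap\{|Q|\leq s\}.
\]
By the Morse lemma and a rescaling, each critical point has a neighborhood identified with $H_2$, on which $Q$ is the function of a chart. Take these neighborhoods disjoint, each inside some $V_a'$.

Let $H^\circ=\{|Q|<1,\ P<\frac12\}$. The gradient lines of $Q$ preserve $P$, $x/|x|$ and $y/|y|$. They give product structures on the parts of $H$ where $Q\geq1$, where $Q\leq-1$ and where $P\geq\frac12$. Choose a metric $\hat g$ on $H$ which on each of these three parts is $dQ^2$ plus a metric on the compact space of gradient lines. Then $H$ has cylindrical ends, $|dQ|_{\hat g}$ is bounded, and $H_{2L}$ has volume $O(L)$.

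There is a diffeomorphism $\Xi_L\colon H_2\to H_{2L}$ that multiplies $Q$ by $L$ and preserves each gradient line outside $H^\circ$. If $i$ is $0$ or $n$, dilate by $\sqrt L$. Otherwise choose a diffeomorphism $\lambda$ of $[0,1]$ with $\lambda(P)=LP$ near $0$ and $\lambda(P)=P$ for $P\geq\frac12$. Choose a cutoff $\chi(Q)\in[0,1]$ that is $0$ near $0$ and $1$ for $|Q|\geq1$. Where $P>0$, let $\Xi_L$ fix $x/|x|$ and $y/|y|$ and send
\[
(Q,P)\longmapsto\bigl(LQ,\ (1-\chi(Q))\lambda(P)+\chi(Q)P\bigr).
\]
Near the origin this is dilation by $\sqrt L$. Near a point with $y=0$ and $x\neq0$, use the coordinates $(Q,\,x/|x|,\,|x|y)$. In them the map multiplies the last entry by a smooth positive function of $Q$. The case $x=0$ is symmetric. So $\Xi_L$ extends to a diffeomorphism.

Outside $H^\circ$, take as coordinates the gradient line and $t=Q$. In these coordinates the family $\Xi_L^*\hat g$ is uniform.

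{\bf Patching.} Let $\beta\colon M\to[0,1]$ be a fixed smooth function, equal to $1$ near the closure of each $H^\circ$ and supported in the interiors of the sets $H_2$. Put
\[
g_L=\beta\,\Xi_L^*\hat g+(1-\beta)(g+L^2\omega^2).
\]
Outside the sets $H^\circ$ this family is uniform in finitely many fixed coordinate systems. Where $\beta=1$ it is isometric to part of $(H,\hat g)$. So every point has a coordinate ball of definite size in which the metric is uniformly positive definite with bounded derivatives. Hence the curvature is bounded and the injectivity radius is bounded below. The same descriptions give $\vol(M,g_L)=\Theta(L)$ and $|\omega|_{g_L}=O(1/L)$.

Outside the sets $H^\circ$, the metric $g_L$ is at least a fixed multiple of $g$. So for small $r_0$, a $g_L$-ball of radius $r_0$ either lies in one of the sets $H_2$ or has small $g$-diameter. In both cases it lies in some $V_a'$. There $|df_a|_{g_L}=O(1/L)$, which gives the last assertion of the lemma. \qed

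\end{document}
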